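\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\FP}{\mathrm{FPdim}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf 1}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\V}{\mathcal V}
\newcommand{\Z}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\CC}{\mathbb C}

\begin{document}

\title[Kaplansky's tenth conjecture up to degeneration]{Kaplansky's tenth conjecture up to degeneration and Morita equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

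\section{Introduction}

Kaplansky's tenth conjecture predicted that complex Hopf algebras of a given dimension fall into finitely many isomorphism classes. It holds for semisimple Hopf algebras [St], and Ocneanu rigidity gives its analogue for fusion categories [ENO]. Without semisimplicity it is false ([AS], [BDG], [G]). Masuoka [M] showed that the first counterexamples collapse under cocycle twisting. Etingof and Gelaki [EG] then found $32$-dimensional Hopf algebras $A(G,V,u,B)^*$ for which even the tensor category of representations varies continuously. This raises the question of whether any form of the conjecture holds for all Hopf algebras.

The examples of [EG] suggest a form. For fixed $G,V,u$ their representation categories are all Morita equivalent, and they all degenerate to one category as $B$ is scaled to zero. A similar picture is known for pointed Hopf algebras with abelian group of grouplikes, where it comes from the classification [AG]. The purpose of this paper is to prove that Morita equivalence and degeneration together account for all continuous families.

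Namely, we show that for every $d$ there are finitely many Morita classes such that \emph{every finite tensor category over $\CC$ of Frobenius--Perron dimension at most $d$ degenerates to a member of one of them}. In particular this applies to $\Rep(H)$ for every Hopf algebra $H$ of dimension at most $d$, with no hypothesis on its radical or coradical. We deduce this from a non-semisimple form of Ocneanu rigidity: every modular category of dimension at most $d$ degenerates to one of finitely many modular categories. We know of no earlier finiteness theorem of this kind for arbitrary Hopf algebras. We do not prove that the degeneration can be omitted. Whether the Morita classes themselves are finite in number remains open.

The proof does not use deformation cohomology. We first show that in positive characteristic the mapping classes of a surface act with finite order on the state spaces of a modular category. This step uses harmonic maps to buildings, together with the argument of Beilinson and Drinfeld [BD] that functions on the Ran space are constant. (Godfard [Go] has applied non-abelian Hodge theory to these representations in the semisimple case, with Ocneanu rigidity as an input.) Open book decompositions then show that the link invariants of a complex modular category are algebraic numbers.

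Next we encode a modular category by finitely many tensors, in the spirit of Meir's treatment of semisimple Hopf algebras [Me]. The polynomial invariants of these tensors are link invariants, so only finitely many closed orbits occur in their orbit closures. The central point is that a limit of such tensors again comes from a finite, rigid and nondegenerate category. Finally, we pass from Drinfeld centers back to tensor categories by taking maximal orders in commutative algebras.

\section{Degenerations and modular categories}

We follow the terminology of [EGNO]. Put $O=\CC[[\hbar]]$ and $K=\CC((\hbar))$.

\begin{definition}
A \emph{formal deformation} of a finite tensor category $\C_0$ is the category $\C_O$ of finitely generated modules over an $O$-algebra which is free of finite rank, with a right exact $O$-linear monoidal structure whose reduction modulo $\hbar$ is $\C_0$. The unit is required to be $O$-flat, and products of projectives to be projective. We say that $\C$ \emph{degenerates} to $\C_0$ if some formal deformation of $\C_0$ has generic fiber $\C\ot_\CC K$. For braided and ribbon categories, the additional structure is part of the deformation.
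\end{definition}

We will freely replace $\hbar$ by a root of $\hbar$.

Let $\B$ be a braided finite tensor category over an algebraically closed field $k$, with simple objects $X_i$. Its coend $L$, with structure maps $i_X:X^*\ot X\to L$, is a Hopf algebra in $\B$ with product $\mu$ and a Hopf pairing $\omega$ [KL]. We call $\B$ \emph{nondegenerate} if $\omega$ is nondegenerate, and \emph{modular} if in addition it has a ribbon twist $\theta$. Semisimplicity is not assumed.

\begin{theorem}\label{modular}
For every $d$ there is a finite list of complex modular categories such that every complex modular category $\B$ with $\FP(\B)\le d$ degenerates to one of them.
\end{theorem}

\begin{theorem}\label{main}
For every $d$ there is a finite list of braided categories such that every complex finite tensor category $\C$ with $\FP(\C)\le d$ degenerates to a finite tensor category $\C_0$ whose center $\Z(\C_0)$ is on the list.
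\end{theorem}

Categories with braided equivalent centers are Morita equivalent [EGNO, Theorem 8.12.3], so we obtain the following.

\begin{corollary}
For every $n$ there are finitely many Morita classes of finite tensor categories such that, for every complex Hopf algebra $H$ of dimension $n$, the category $\Rep(H)$ degenerates to a member of one of them.
\end{corollary}

We now collect the facts about modular categories that we need. If $\B$ is nondegenerate, then $L$ has a two-sided integral $\Lambda:\one\to L$, which is fixed by the antipode. We normalize it by $\omega(\Lambda\ot\Lambda)=1$. Then $\lambda=\omega(\Lambda\ot\id)$ is a two-sided cointegral. For modular $\B$, one considers ribbon graphs which have, besides the usual labelled (\emph{blue}) edges, unlabelled (\emph{red}) closed components, evaluated by means of $\Lambda$. Let $\delta\ne0$ be the value of a red unknot with framing $1$. Facts (T1)--(T3) are proved in [DGGPR] in any characteristic, and (T4) is proved in [GR].

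\smallskip
(T1) The projective objects carry a modified trace $t$. The resulting pairing $\Hom(X,Y)\times\Hom(Y,X)\to k$ is perfect if $Y$ is projective. The trace assigns a number $\langle\Gamma\rangle$ to each closed graph $\Gamma\subset S^3$ with a projective edge. Up to a power of $\delta$, this number is an invariant $Z(M,\Gamma_{\rm blue})$, where $M$ is obtained by surgery on the red components.

(T2) We can and do normalize $t$ so that a red meridian around a projective object $Y$ acts by $\sum_a f_a\circ f^a$, where $f_a,f^a$ are dual bases of $\Hom(\one,Y)$ and $\Hom(Y,\one)$.

(T3) Up to powers of $\delta$, $Z$ extends to a TQFT. The state space of a connected surface $\Sigma$ with labelled framed points is finite-dimensional, and is an additive functor of the tensor product of the labels. It is spanned by graphs in any one handlebody bounded by $\Sigma$. If some label is projective, the invariant of a mapping torus is the trace of the mapping class.

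(T4) In characteristic zero, $\B$ has a simple projective object $S$, and the span of the characters of projective objects is stable under $SL_2(\mathbb Z)$. Consequently, a red component encircled by an $S$-labelled meridian of either orientation can be replaced by a fixed linear combination of blue components.
\smallskip

Write $\B$ as the category of modules over a basic algebra $A$, with tensor product given by a bimodule $T$. The \emph{size} of $\B$ is $\max(\dim A,\dim T)$. It is at most $\FP(\B)^2$.

\begin{lemma}\label{constr}
Modular categories of bounded size, together with $\Lambda$ and $t$, are parametrized by a constructible set defined over $\mathbb Z$. The morphism spaces between given tensor products of simple objects, $L$ and their duals, and the value of a given diagram, depend constructibly on the parameter.
\end{lemma}

\begin{proof}
The algebra $A$, the bimodule $T$, the unit, the constraints, the braiding and the twist are given by finitely many matrices subject to polynomial equations. Rigidity amounts to exactness of $\ot$ together with the existence of a dual of the module $A$. The coend is a cokernel built from this module. So every condition and every construction involved is first order in the matrix entries, and Chevalley's theorem applies.
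\end{proof}

\section{Mapping class groups in positive characteristic}

In this section $\B$ is modular and $k$ has characteristic $p>0$.

\begin{theorem}\label{finite}
The scalar $\delta$ is a root of unity. If $\Sigma$ is a closed connected surface with labelled framed points, and one label is projective, then every mapping class preserving the labels acts on the state space with finite order.
\end{theorem}

The proof takes up the remainder of this section. By the Frobenius--Perron theorem, the real Grothendieck ring of $\B$ has an element
\[
e=\sum_i w_i[X_i],\qquad w_i>0,\qquad \FP(e)=1,\qquad [X]\,e=\FP(X)\,e .
\]
In particular $e^2=e$. We start with a version of Vafa's theorem (cf.\ [E]).

\begin{lemma}\label{vafa}
The twist $\theta$ has finite order, and $\delta$ is a root of unity.
\end{lemma}

\begin{proof}
Let $\nu:k^\times\to\mathbb R$ be a homomorphism, and let $P_i$ be the projective cover of $X_i$. For an automorphism $f$ of $X$ put
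\[
\nu(f)=\sum_i\FP(X_i)\,\nu\bigl(\det f|_{\Hom(P_i,X)}\bigr).
\]
This is additive under composition. Decomposing $X$ by the eigenvalues of $f$ shows that $\nu(f\ot\id_Y)=\nu(f)\FP(Y)$. The function $\tau(X)=\nu(\theta_X)$ is a linear form on the Grothendieck ring.

By the lantern relation, $\theta_{X\ot Y\ot Z}(\theta_X\ot\theta_Y\ot\theta_Z)$ is a product of conjugates of the twists of the three pairs. Apply $\nu$ and substitute $Y=Z=e$. We get $\tau(X)+3\FP(X)\tau(e)=3\FP(X)\tau(e)$, so $\tau=0$. Since $\nu$ is arbitrary, each $\theta_{X_i}$ is a root of unity. As $p>0$, the twist has finite order on a projective generator, hence on all objects.

Lyubashenko's automorphisms $\mathcal S,\mathcal T$ of $L$ satisfy $(\mathcal S\mathcal T)^3=\delta^{\pm1}\mathcal S^2$ and $\mathcal S^4=\theta_L^{-1}$, and $\mathcal T$ is induced by $\theta$ [L]. Taking determinants on $\Hom(\bigoplus P_i,L)$ shows that $\delta$ is a root of unity.
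\end{proof}

Let $C$ be the complement of the marked points in $\Sigma$. Make $C$ a complex algebraic curve, and fix a nowhere vanishing continuous vector field on it. Add $n$ moving points, framed by this field and labelled $Y_1,\dots,Y_n$. The state spaces form a $k$-local system $\V(Y_1,\dots,Y_n)$ on the configuration space $\mathrm{Conf}_n(C)$, with parallel transport given by braids in $\Sigma\times[0,1]$. These local systems have the following properties.
\begin{enumerate}
\item[(a)] They are compatible with permutations of the points. They are exact in each $Y_j$, because tensoring with the projective label splits exact sequences.
\item[(b)] When the first two points move together as a close pair, the local system is $\V(Y_1\ot Y_2,Y_3,\dots,Y_n)$.
\item[(c)] The monodromy around each boundary divisor of the Fulton--MacPherson compactification has finite order. Indeed, it rotates a cluster of points, so it is a product of commuting twists and their inverses.
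\end{enumerate}

\begin{proposition}\label{holonomy}
For every object $Y$, the local system $\V(Y)$ on $C$ has finite monodromy.
\end{proposition}

\begin{proof}
It is enough to show that all monodromy eigenvalues of the $\V(X_i)$ are roots of unity. For then, by (a) and since $p>0$, the monodromy group of $\V(Y)$ is a finitely generated linear torsion group, hence finite.

Suppose that an eigenvalue $a$ has infinite order. The local systems with at most three simple labels, and their identifications and composition series coming from (a) and (b), are defined over a finitely generated field containing $a$. By [T, Lemma 4.1], this field embeds in a local field in which $|a|\ne1$. The local field is non-archimedean because $p>0$. By (c), Proposition \ref{spectral} of the Appendix attaches holomorphic symmetric differentials $s_m$, $m\ge1$, to our local systems.

Fix $m$, a coordinate disc $D\subset C$, and a holomorphic vector field $v(z)\partial_z$ on $D$. Put $\xi=\sum_jv(z_j)\partial_{z_j}$. For $n\le3$ define a function on $\mathrm{Conf}_n(D)$ by
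\[
f_n=\sum_{i_1,\dots,i_n}w_{i_1}\cdots w_{i_n}\,s_m\bigl(\V(X_{i_1},\dots,X_{i_n})\bigr)(\xi).
\]
It is symmetric by (a). Since $\xi$ is tangent to the diagonals, $f_n$ extends over their general points by Proposition \ref{spectral}(iv). By Hartogs' theorem it is holomorphic on $D^n$. Property (b), the additivity of $s_m$ and the equation $e^2=e$ give
\[
f_2(z,z)=f_1(z),\qquad f_3(z,z,z')=f_2(z,z').
\]
Differentiate the second identity in $z'$ at $z'=z$. By symmetry, the left side gives $\frac13f_1'(z)$ and the right side gives $\frac12f_1'(z)$. Hence $f_1$ is constant.

Now $f_1=v^mg_m$, where $g_m=\sum_iw_i\,s_m(\V(X_i))(\partial_z)$ does not depend on $v$. Taking $v=1$ and $v=z$, we get $g_m=0$. By Proposition \ref{spectral}(i), at each point of $D$ we have $g_m=\sum_{i,j}w_i\alpha_{ij}^m$, with complex numbers $\alpha_{ij}$ independent of $m$. These sums vanish for all $m\ge1$ and the $w_i$ are positive, so all $\alpha_{ij}$ are zero. Thus every $s_m(\V(X_i))$ vanishes. This contradicts Proposition \ref{spectral}(iii), since $|a|\ne1$.
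\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $\mathcal D$ be the set of operators of Dehn twists of $\Sigma$, multiplied by arbitrary powers of $\delta$. A power of any mapping class is a product of Dehn twists and their inverses. So it suffices to show that $\mathcal D$ generates a finite group.

Each element of $\mathcal D$ has finite order. To see this, choose a handlebody in which the curve bounds a disc. The Dehn twist applies $\theta^{\pm1}$ to the strands crossing the disc, and Lemma \ref{vafa} applies.

The set $\mathcal D$ is also finite. Let $Y$ be the projective label and $G$ a projective generator. Since $i_G$ is an epimorphism, $\id_Y\ot\Lambda$ lifts to a morphism $b:Y\to Y\ot G^*\ot G$. Up to a power of $\delta$, a Dehn twist acts by inserting a red copy of its curve, with framing $\pm1$, in $\Sigma\times[0,1]$. Using $b$, we can write this operator as $\ev\circ h\circ b$. Here $h$ moves a framed point labelled $G$ around a loop in $C$, the label $Y$ having been replaced by $Y\ot G^*$. By Proposition \ref{holonomy} and Lemma \ref{vafa}, there are finitely many possibilities for $h$.

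So $\mathcal D$ is a finite set of torsion elements which is stable under conjugation by the group it generates. By Dietzmann's lemma, this group is finite.
\end{proof}

\section{Algebraicity of link invariants}

\begin{theorem}\label{algebraic}
Let $\B$ be a complex modular category and $S$ a simple projective object. Let $\Gamma\subset S^3$ be a framed link with red and blue components. Suppose that the blue components are labelled by simple objects, at least one of them by $S$. Then $\langle\Gamma\rangle$ is an algebraic number.
\end{theorem}

We need a topological lemma. For even $N$, an \emph{$N$-move} on a framed link either inserts $\pm N$ half twists between two adjacent strands or changes a framing by $\pm N$.

\begin{lemma}\label{book}
Let $\Gamma$ be a framed oriented link in a closed connected oriented $3$-manifold $M$, and let $U$ be a $0$-framed meridian of a component $\Gamma_1$. Then $N$-moves turn $\Gamma\cup U$ into a link $\Gamma'\cup U'$, where $U'$ is the binding of an open book with its page framing, and $\Gamma'$ is transverse to the pages.
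\end{lemma}

\begin{proof}
There is an open book with connected binding which has a page $\Pi$ containing $\Gamma$ (see [Et]). Push the components of $\Gamma$ off $\Pi$ to distinct nearby pages on the positive side. Choose disjoint arcs which cut $\Pi$ into a disc $\Pi_0$.

Along each arc, on the negative side of $\Pi$, form the Murasugi sum with the fiber surface of the $(2,N)$ torus link. The resulting surface $\Pi'\supset\Pi$ is again a page of an open book of $M$ [Sta]. Locally, one half-twisted band has been replaced by $N$ of them. Deleting all $N$ bands at each arc gives $\Pi_0$. So $U'=\partial\Pi'$ differs from $\partial\Pi_0$, framings included, by $N$-moves performed away from $\Gamma$.

Each component of $\Gamma$ lies in a page of the new open book. Push a finger from it, within its parallel copy of $\Pi$, to a point of the binding away from the arcs. Let the tip of the finger wind positively around the binding, once for $\Gamma_1$ and $N/2$ times for every other component. The first operation makes $\partial\Pi_0$ a meridian of $\Gamma_1$, and the others are $N$-moves. Each component now consists of an arc in a page and a positively transverse arc. A small tilt makes it transverse.
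\end{proof}

\begin{proof}[Proof of Theorem \ref{algebraic}]
First let $\B$ be a modular category in characteristic $p$ which has a simple projective object $S$ with the replacement property in (T4). We claim that $Z(M,\Gamma)\in\overline{\mathbb F}_p$ for every blue link $\Gamma\subset M$ with a component $\Gamma_1$ labelled $S$.

Let $U$ be a red meridian of $\Gamma_1$, and encircle it by an $S$-labelled meridian, oriented so that $U$ surrounds $S\ot S^*$. By (T2), this multiplies the invariant by $t_S(\id)^{-1}$. By (T4), $U$ and its meridian can be replaced by a linear combination of blue labels on $U$. By Lemma \ref{vafa}, there is an even $N$ such that $N$-moves do not change invariants of blue links. So we may replace $\Gamma\cup U$ by the link $\Gamma'\cup U'$ of Lemma \ref{book}.

Now use (T4) backwards, making $U'$ red with an $S$-labelled meridian. Surgery on $U'$ yields a mapping torus, in which $\Gamma'$ and this meridian are transverse to the fibers. By (T3) and Theorem \ref{finite}, we conclude that $t_S(\id)^{-1}Z(M,\Gamma)\in\overline{\mathbb F}_p$. For two oppositely oriented $S$-labelled fibers in $S^2\times S^1$ we have $Z=\dim\End(S)=1$. Hence $t_S(\id)\in\overline{\mathbb F}_p$, and the claim follows. Since $\delta$ is a root of unity, the numbers $\langle\Gamma\rangle$ also lie in $\overline{\mathbb F}_p$.

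Finally, fix a red and blue link and a bound on the size. By Lemma \ref{constr}, the values of $\langle\Gamma\rangle$ over all such pairs $(\B,S)$ and all labellings form a constructible subset of the affine line, defined over $\mathbb Z$. If it were infinite over $\CC$, it would be cofinite, and hence cofinite in every large characteristic. This contradicts the claim. So it is a finite set of algebraic numbers.
\end{proof}

\section{Limits of modular categories}

Let $\B$ be a complex modular category and $S$ a simple projective object. Then $W=\bigoplus_iS\ot X_i$ is a projective generator, so $\dim\Hom(W\ot Z,\one)$ is at least the length of $Z$. Therefore, for any integer $r\ge\FP(W)\max_i\FP(X_i)$,
\begin{equation}\label{bound}
r\,\dim\Hom(W\ot Z,\one)\ge\FP(W\ot Z)\qquad\text{for all }Z\in\B .
\end{equation}
Fix such an $r$. One value of $r$ serves for all $\B$ of bounded size.

A \emph{letter} is one of the objects $X_i,X_i^*,L,L^*$. A \emph{word} is a tensor product of at most $10(r+1)^2$ letters, and it is \emph{admissible} if it contains $S$ or $S^*$. The \emph{structural morphisms} are:
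\begin{itemize}
\item the braidings and twists of letters, and their inverses;
\item the evaluations and coevaluations of letters;
\item the maps $i_X$ for letters $X$, the maps $\mu,\lambda,\omega$, and the copairing inverse to $\omega$.
\end{itemize}
Consider the spaces $H(w,w')=\Hom(w,w')$, where at least one of the words $w,w'$ is admissible. The \emph{system} of $(\B,S)$ is the following finite collection of tensors on these spaces, each taken whenever all the spaces involved are defined:
\begin{itemize}
\item identity morphisms, composition, and tensoring with the identity of a letter;
\item composition on either side with $\id\ot s\ot\id$, for $s$ structural;
\item the traces $t$, and the copairings inverse to the pairings of (T1).
\end{itemize}

\begin{theorem}\label{limit}
Suppose that there are $O$-lattices $H_O(w,w')\subset H(w,w')\ot K$ for which all tensors of the system are integral. Then $\B$ degenerates to a modular category $\B_0$ which depends only on the reduction of the system modulo $\hbar$.
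\end{theorem}

We prove this in five lemmas. Let $\cP_O$ be the category of summands of direct sums of admissible words, with morphisms given by the lattices, and let $\cP_0$ be its reduction. Tensor products are defined as far as the length of words allows. Since $O$ is complete, idempotents and split embeddings lift from $\cP_0$ to $\cP_O$. For $Y\in\cP_0$, let $d(Y)$ be the Frobenius--Perron dimension of the generic fiber of its lift. The function $d$ is additive and multiplicative.

\begin{lemma}\label{unit}
In $\cP_0$ the following hold.
\begin{enumerate}
\item We have $\End(S)=\CC$, and there are no nonzero morphisms between $S$ and any other indecomposable object.
\item Any two nonzero morphisms from objects of $\cP_0$ to $\one$ factor through each other.
\item For $Y,Z\in\cP_0$, the object $Z\ot Y$ has $Y^{\oplus\dim\Hom(Z,\one)}$ as a direct summand.
\end{enumerate}
\end{lemma}

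\begin{proof}
The space $\End(S)$ is one-dimensional, and the trace pairings remain perfect modulo $\hbar$. So any nonzero morphism to or from $S$ splits, and likewise for $S^*$. This proves (1).

After braiding, an admissible word has the form $Z\ot S$ or $Z\ot S^*$. The two cases are symmetric, and the two evaluation maps differ by an isomorphism. A nonzero morphism $f:Z\ot S\to\one$ equals $\ev\circ(f'\ot\id)$ for a nonzero $f':Z\to S^*$, and $f'$ has a section. So $f$ and $\ev:S^*\ot S\to\one$ factor through each other. This implies (2).

Choose an indecomposable summand $P_{\one}$ of $S^*\ot S$ with a nonzero map $\epsilon:P_{\one}\to\one$. Indecomposable objects have local endomorphism rings. Hence (2) shows that $P_{\one}$ is the only indecomposable object with a nonzero map to $\one$, and that $\Hom(P_{\one},\one)=\CC\epsilon$. Thus $P_{\one}$ occurs in $Z$ with multiplicity $\dim\Hom(Z,\one)$. The map $\id_S\ot\ev$ has a section by the zigzag identity, so $\id_S\ot\epsilon$ has one too. The same holds for $S^*$. Therefore $\epsilon\ot\id_Y$ has a section for every $Y\in\cP_0$, which proves (3).
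\end{proof}

Let $P$ be the direct sum of all admissible words of length at most $r$.

\begin{lemma}\label{generator}
Every object of $\cP_O$ is a summand of a multiple of $P$.
\end{lemma}

\begin{proof}
Let $\mathcal I_j$ be the set of isomorphism classes of indecomposable summands in $\cP_0$ of admissible words of length at most $j$. Suppose that $\mathcal I_{r+1}$ has distinct elements $Y_0,\dots,Y_r$. Put $Z=W\ot Y_0\ot\dots\ot Y_r$, and let $Z_a$ be the same product with $Y_a$ omitted. Then $Z\cong Z_a\ot Y_a$. The dimension of $\Hom(Z_a,\one)$ can be computed on the generic fiber. So by Lemma \ref{unit}(3) and \eqref{bound}, $Y_a$ occurs in $Z$ at least $d(Z_a)/r$ times. Hence
\[
d(Z)\ge\sum_{a=0}^r\frac{d(Z_a)\,d(Y_a)}{r}=\frac{r+1}{r}\,d(Z),
\]
which is absurd.

Thus the nonempty sets $\mathcal I_1\subset\dots\subset\mathcal I_{r+1}$ have at most $r$ elements, and $\mathcal I_j=\mathcal I_{j+1}$ for some $j\le r$. Adding one letter at a time, we see that all longer admissible words have their summands in $\mathcal I_j$. The statement lifts from $\cP_0$ to $\cP_O$.
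\end{proof}

Let $\B_O$ be the category of finitely generated right modules over $\End_{\cP_O}(P)$, viewed as contravariant functors on $\cP_O$. Let $\B_0$ be its reduction. The projective objects of these categories are $\cP_O$ and $\cP_0$, and the generic fiber of $\B_O$ is $\B\ot K$.

By Lemma \ref{generator}, concatenation of words defines a tensor product on all of $\cP_O$, with associativity constraint, braiding and twist. The axioms hold because they hold over $K$. Extend these structures to $\B_O$ by right exactness. For a module $F$ and projectives $Y,Z$ we have
\begin{equation}\label{day}
(F\ot Y)(Z)=F(Z\ot Y^*),
\end{equation}
since both sides are right exact in $F$ and agree for projective $F$. If $Y\ne0$, then by Lemma \ref{unit}(3) every projective $Y'$ is a summand of $Y'\ot Y\ot Y^*$. Therefore $-\ot Y$ is exact and faithful.

For a word $w$, let $[w]$ be the module $H_O(-,w)$. For the short words used below, \eqref{day} gives $[w]\ot Y=[w\ot Y]$. In particular $[\one]$ is an $O$-flat unit object, and the evaluations and coevaluations make the projective objects dualizable. The natural map $[w]\ot[w']\to[w\ot w']$ is an isomorphism, because it becomes one after tensoring with $S$. So the structural morphisms are morphisms in $\B_O$. By Lemma \ref{unit}(2), the unit of $\B_0$ is simple.

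The next argument is modelled on one in [KMMZ].

\begin{lemma}\label{proj}
For $F\in\B_0$ and $Y\in\cP_0$, the object $F\ot Y$ is projective.
\end{lemma}

\begin{proof}
Let $Q$ be the sum of the indecomposable projectives, so that $Q^*\cong Q$. We have just seen that the matrix of $-\ot Q$ on the indecomposable projectives has positive entries. Let $\rho$ be its Frobenius--Perron eigenvalue and $\sum_Yc_Y[Y]$ a positive eigenvector. Put $|F|=\sum_Yc_Y\dim F(Y)$. By \eqref{day}, $|F\ot Q|=\rho|F|$.

Let $n(F)=|F'|$, where $F'$ is the sum of the non-projective indecomposable summands of $F$. By Lemma \ref{unit}(1), $S$ forms a block by itself. So it splits off $F'\ot Q$ with multiplicity $\dim F'(S\ot Q)\ge\sum_Y\dim F'(Y)$. Hence there is $\rho'<\rho$ such that $n(F\ot Q)\le\rho'\,n(F)$ for all $F$.

On the other hand, for large $j$ the object $Q^{\ot j}$ contains at least $c\rho^j$ copies of $Q$, for a constant $c>0$. Thus
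\[
c\rho^j\,n(F\ot Q)\le n(F\ot Q^{\ot j})\le(\rho')^j\,n(F),
\]
and so $n(F\ot Q)=0$.
\end{proof}

\begin{lemma}\label{rigid}
The category $\B_0$ is a finite ribbon category, and $\FP(\B_0)=\FP(\B)$.
\end{lemma}

\begin{proof}
For any $F$, the functor $-\ot F\ot Q$ is exact by Lemma \ref{proj}. Since $-\ot Q$ is exact and faithful, $-\ot F$ is exact. When the tensor product is biexact, the cokernel of a map between dualizable objects is dualizable, its dual being the kernel of the transposed map. So $\B_0$ is rigid. The ribbon condition holds on projective objects, hence on all objects.

Lifting defines a ring homomorphism from the Grothendieck ring of projectives of $\B_0$ to that of $\B$. It has a nonnegative matrix and preserves $\dim\Hom(-,\one)$. By the uniqueness of Frobenius--Perron eigenvectors, it preserves Frobenius--Perron dimensions. For the same reason it sends the regular element $R$, normalized by $\dim\Hom(R,\one)=1$, to the regular element. The dimension of the category is $\FP(R)$.
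\end{proof}

\begin{lemma}\label{nondeg}
The category $\B_0$ is nondegenerate.
\end{lemma}

\begin{proof}
Let $L_0$ be the coend of $\B_0$, and let $\bar L$ be the reduction of $[L]$. For a word $w$, the map $i_w$ is composed of braidings, $\mu$, and the maps $i_X$ for letters. So the maps $i_Y$ for projective $Y$ reduce to a dinatural family, which defines a morphism $\iota:L_0\to\bar L$. The identities defining $\mu$ and $\omega$ reduce as well. Thus $\iota$ is multiplicative, and it pulls $\bar\omega$ back to the pairing of $L_0$. The pairing $\bar\omega$ is nondegenerate, since its inverse belongs to the system. It remains to show that $\iota$ is an isomorphism.

By (T2), the functional $\lambda_0=\bar\lambda\iota$ acts on projective objects by $\sum_af_a\circ f^a$. This natural endomorphism is nonzero on $P_{\one}$, and its image is always a multiple of $\one$. So $\lambda_0$ is a nonzero cointegral of $L_0$, and its composite with the product of $L_0$ is a nondegenerate form [KL]. This form factors through $\iota\ot\iota$. Hence $\iota$ is injective.

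The coend of a finite tensor category has the Frobenius--Perron dimension of the category. Also $\bar L\ot S$ lifts to $L\ot S$. So Lemma \ref{rigid} and its proof give
\[
\FP(\bar L)=\FP(\B)=\FP(\B_0)=\FP(L_0),
\]
and $\iota$ is an isomorphism.
\end{proof}

The category $\B_0$ was built from the reduced system alone, so Theorem \ref{limit} is proved.

\section{The finiteness theorems}

\begin{lemma}\label{contraction}
Every complete contraction of tensors from the system of $(\B,S)$ is an algebraic number.
\end{lemma}

\begin{proof}
Use the trace pairings to view each tensor as a multilinear form. It is then the value $\langle\Gamma\rangle$ of a closed graph with empty coupons, into which the arguments are inserted. A contraction is a sum over dual bases placed in two coupons. If the coupons belong to different graphs, this joins the two graphs along the corresponding strands. If they belong to the same graph, then by (T2) it joins the strands and surrounds them with a red meridian. So a complete contraction is a product of values of closed graphs, each of which has an $S$-labelled edge and only structural coupons.

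It remains to remove the edges labelled $L$, which is done by the calculus of [KL]. The map $i_L$, its analogue for $L^*$, and the inverse of $\omega$ are expressed through the Hopf algebra structure, $\omega$ and $\Lambda$. Since $L$ is a Frobenius algebra, $\id_L$ is obtained by composing the form $\lambda\mu$ with a copairing built from $\Lambda$, the coproduct and the antipode. Insert this expression in every $L$-edge. Then every chain of $L$-edges starts at some $\Lambda$, or at some $i_X$ with $X$ simple. The defining formulas for the Hopf structure and for $\omega$ now replace the $L$-edges by pairs of parallel strands. The result is a link as in Theorem \ref{algebraic}, with one additional red component for each $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{modular}]
Consider all pairs $(\B,S)$ with $\B$ of size at most $d^2$, and use the same $r$ for all of them. There are finitely many possibilities for the alphabet and for the dimensions of the spaces $H(w,w')$, so we may fix these. After a choice of bases, the system is a point of a finite-dimensional representation $\mathbb T$ of the reductive group $\mathbb G=\prod GL(H(w,w'))$. By Lemma \ref{constr}, the points obtained in this way form a constructible set $\mathcal Y$.

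By the first fundamental theorem of invariant theory, $\CC[\mathbb T]^{\mathbb G}$ is generated by complete contractions. By Lemma \ref{contraction}, the image of $\mathcal Y$ in $\mathbb T/\!/\mathbb G$ is therefore countable. It is also constructible, hence finite. Each fiber of the quotient map contains exactly one closed orbit. So there are finitely many closed orbits such that the orbit closure of any $y\in\mathcal Y$ contains one of them.

By the Hilbert--Mumford theorem, some one-parameter subgroup $\phi$ of $\mathbb G$ has $\lim_{\hbar\to0}\phi(\hbar)y$ in that closed orbit. The lattices $\phi(\hbar)^{-1}(H(w,w')\ot O)$ satisfy the hypothesis of Theorem \ref{limit}, and the reduced system is this limit. So $\B$ degenerates to a modular category determined by the closed orbit.
\end{proof}

To deduce Theorem \ref{main} we need two more lemmas. The first deals with the fact that $\Z(\C)$ need not be ribbon.

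\begin{lemma}\label{ribbon}
Every complex finite tensor category $\C$ is the even part of a $\mathbb Z/2$-graded tensor category $\C'=\C\oplus\C\beta$, with $\beta$ invertible, such that $\Z(\C')$ is ribbon.
\end{lemma}

\begin{proof}
Radford's theorem gives an invertible object $\alpha$ and a monoidal isomorphism $\varrho:\alpha X\alpha^{-1}\cong X^{****}$. The pair $(\alpha,\varrho)$ is obtained from the Nakayama functor [FSS]. Hence it is preserved by tensor equivalences, and the pair of a graded category restricts to that of its trivial component. An invertible object $\beta$ with a monoidal isomorphism $j:\beta X\beta^{-1}\cong X^{**}$ defines a pivotal structure on the center, and hence a twist $\theta$. By [Sh], the ratio of $\theta_{X^*}$ and $\theta_X^*$ is the tensor automorphism of the identity given by the ratio of $(\beta,j)^2$ and $(\alpha,\varrho)$.

Form the crossed product $\C\rtimes\mathbb Z$, in which the generator $\beta$ acts by the double dual. It has a tautological isomorphism $j$, which we may rescale by a character of $\mathbb Z$. The isomorphism $\varrho$ gives $z=\alpha^{-1}\beta^2$ a half-braiding with $\C$. As the double dual preserves $(\alpha,\varrho)$, this extends to a half-braiding with $\C\rtimes\mathbb Z$, again up to a character. Choose the latter character so that $z$ has trivial self-braiding. Let $\C'$ be the de-equivariantization by the powers of $z$, and rescale $j$ so that it descends to $\C'$. Both choices are possible because $z$ has nonzero degree.

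In $\C'$ the square of $(\beta,j)$ agrees with the Radford pair on $\C$. So the two differ by a character of $\mathbb Z/2$. If this character is trivial, we are done.

Otherwise, $\theta_{X^*}=(-1)^{\deg X}\theta_X^*$ on $\Z(\C')$. Let $E$ be the unit object with the half-braiding $(-1)^{\deg}$. Since $\beta$ is odd, $\theta_E=-1$, and so $\theta_{E\ot X}=-(-1)^{\deg X}\theta_X$. Let $\vartheta$ and $\vartheta'$ be the functionals on the coend of $\Z(\C')$ corresponding to $\theta$ and $(-1)^{\deg}\theta$. The invariance of $\Lambda$ under the antipode gives $\vartheta'\Lambda=\vartheta\Lambda$. Its invariance under multiplication by the grouplike element of $E$ gives $\vartheta'\Lambda=-\vartheta\Lambda$. Hence $\vartheta\Lambda=0$. But by the balancing axiom, the Fourier transform of $\theta$ is $(\vartheta\Lambda)\theta^{-1}$, and the Fourier transform is invertible because $\Z(\C')$ is nondegenerate. This is a contradiction.
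\end{proof}

For the second lemma we use two published results. An algebra in a finite tensor category has no nonzero nilpotent ideals if and only if it is a product of simple algebras, and in that case it is exact [CST]. If $I$ is a simple commutative algebra in a nondegenerate category $\B$, then its modules form a finite tensor category $\B_I$. Its local modules form a nondegenerate category $\B_I^{\rm loc}$ of dimension $\FP(\B)/\FP(I)^2$, and $\Z(\B_I)\simeq\B\boxtimes(\B_I^{\rm loc})^{\rm rev}$ [SY].

\begin{lemma}\label{order}
If $\Z(\C)$ degenerates to a nondegenerate braided category $\B_0$, then $\C$ degenerates to a finite tensor category with center $\B_0$.
\end{lemma}

\begin{proof}
Let $\B_O$ be the deformation. We have $\C\simeq\Z(\C)_I$, where $I$ is the canonical simple commutative algebra, of dimension $\FP(\C)$. An \emph{order} is a lattice in $I\ot K$ which is a unital subalgebra in $\B_O$. Orders exist: take $\one+\hbar^nM$, for any lattice $M$ and large $n$. The lattices stable under a fixed order are bounded up to homothety, because $I$ is an absolutely simple $I$-module. Every order $R$ has $\Hom(\one,R)=O$. So there is a maximal order $R$.

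Let $J\subset R$ be the preimage of the largest nilpotent ideal of $R/\hbar$. Then $R/J$ is a product of simple algebras. It is in fact simple, since a product decomposition would lift to $R$ by the Chinese remainder theorem and completeness.

Let $J^{-1}$ be the largest lattice with $J^{-1}J\subset R$. If $n$ is minimal with $J^n\subset\hbar R$, then $J^{-1}$ contains $\hbar^{-1}J^{n-1}$, so $J^{-1}\not\subset R$. The multipliers of $J$ form an order, which equals $R$ by maximality. Hence $J^{-1}J\ne J$, and so $J^{-1}J=R$. Let $q$ be maximal with $\hbar R\subset J^q$. Then $\hbar J^{-q}$ is an ideal not contained in $J$, which means that $\hbar R=J^q$.

Now $R'=\bigoplus_{i=0}^{q-1}\hbar^{-i/q}J^i$ is an order over $\CC[[\hbar^{1/q}]]$. Its reduction $I_0=\bigoplus_iJ^i/J^{i+1}$ is strongly $\mathbb Z/q$-graded, with simple part of degree zero. The largest nilpotent ideal of $I_0$ is stable under automorphisms, hence graded, hence zero. As above, $I_0$ is simple.

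The $R'$-modules form a formal deformation of $\C_0=(\B_0)_{I_0}$ whose generic fiber is obtained from $\C$ by extension of scalars. Reduction preserves Frobenius--Perron dimensions, as in Lemma \ref{rigid}. So $\FP(I_0)^2=\FP(\B_0)$, and therefore $\Z(\C_0)\simeq\B_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\C'$ be as in Lemma \ref{ribbon}. Then $\B'=\Z(\C')$ is modular of dimension at most $4d^2$. By Theorem \ref{modular}, it is the generic fiber of a deformation $\B'_O$ of a category $\B'_0$ from a finite list.

Let $E\in\B'$ be the unit object with the half-braiding $(-1)^{\deg}$. Its centralizer is the equivariantization of $\Z(\C)$ under conjugation by $\beta$. So $\Z(\C)$ is the category of local modules over the algebra $\one\oplus E$.

Choose a lattice $E_O$ in $E\ot K$. Its reduction $E_0$ has dimension $1$, so it is invertible. All lattices in $\one\ot K$ are homothetic, since the unit of $\B'_0$ is simple. So after adjoining $\hbar^{1/2}$ and rescaling $E_O$, the multiplication $E_O\ot E_O\to\one$ becomes an isomorphism. The double braiding with $E_O$ squares to the identity and is nontrivial on some projective object. It therefore remains nontrivial modulo $\hbar$, and $E_0\not\cong\one$.

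The local modules over $\one\oplus E_O$ form a direct factor of the category of all its modules. They give a degeneration of $\Z(\C)$ to the nondegenerate category $\B_0=(\B_0')^{\rm loc}_{\one\oplus E_0}$. There are finitely many choices for $\B'_0$ and $E_0$, hence for $\B_0$. The theorem now follows from Lemma \ref{order}.
\end{proof}

\section{Appendix}

Here we derive the properties of symmetric differentials used in Proposition \ref{holonomy}. The construction goes back to Gromov--Schoen [GS], Katzarkov and Eyssidieux. We use the accounts in [BBT] and [DM].

Let $\mathbb F$ be a non-archimedean local field. Let $U$ be the complement of a simple normal crossing divisor $D$ in a smooth connected complex projective variety $\bar U$.

\begin{proposition}\label{spectral}
To each $\mathbb F$-local system $\V$ on $U$ with finite monodromy around the components of $D$, one can canonically attach holomorphic sections $s_m(\V)$ of $S^m\Omega^1_U$, $m\ge1$, with the following properties.
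\begin{enumerate}
\item[(i)] At each point there are finitely many covectors $\alpha_j$ such that $s_m(\V)=\sum_j\alpha_j^m$ for all $m$.
\item[(ii)] Each $s_m$ is additive on short exact sequences.
\item[(iii)] If all $s_m(\V)$ vanish, then all monodromy eigenvalues of $\V$ have absolute value $1$.
\item[(iv)] Let $U_0$ be a component of $D$ with the other components removed. Suppose that its normal bundle is topologically trivialized, so that $\V$ induces a local system $\V_0$ on $U_0$. Let $\xi$ be a holomorphic vector field near a general point of $U_0$ which is tangent to $U_0$. Then $s_m(\V)(\xi)$ extends holomorphically across $U_0$, and restricts there to $s_m(\V_0)(\xi|_{U_0})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $D$ is empty. A \emph{pluriharmonic norm} on $\V$ is an equivariant pluriharmonic map from the universal cover to the building of norms on the fiber. An equivariant map of minimal energy is pluriharmonic, and such a map exists if $\V$ is semisimple ([GS], [BBT]). On a dense open set, the norm is locally diagonal in a flat basis $e_j$. The power sums of the forms $\alpha_j=\partial\log\|e_j\|$ extend holomorphically to $U$. They do not depend on the pluriharmonic norm [DM, Theorem B], and they commute with holomorphic pull-back [BBT, Proposition 10.37].

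Define $s_m(\V)$ as the $m$-th power sum for the semisimplification of $\V$. Then (i) and (ii) are clear. If all $s_m$ vanish, the norm is flat, which gives (iii).

To see that $s_m$ commutes with pull-back, we must check that a pluriharmonic norm on a non-semisimple $\V$ gives the same power sums. Let $\mathcal W\subset\V$ be a local subsystem, and consider the induced norm on $\V'=\mathcal W\oplus\V/\mathcal W$. Every chamber of the building lies in an apartment adapted to $\mathcal W$. So the induced norm has the same forms $\alpha_j$ almost everywhere, and the same energy.

This energy is minimal. Indeed, the monodromy of $\V'$ is a limit of conjugates of the monodromy of $\V$, and the pointwise stabilizer of a bounded subset of the building is open. So any equivariant Lipschitz map for $\V'$, restricted to a fundamental domain, defines one for $\V$ with the same energy. Induction on the length of $\V$ finishes the check.

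In general, Kawamata's covering lemma [La, 4.1.12] gives a finite map $f:Y\to\bar U$, with $Y$ smooth and projective, such that $f^*\V$ extends to $Y$. The map can be taken unramified over any given point of $U$. Any two such covers are dominated by a resolution of a Galois cover. By compatibility with pull-back, the differentials on $Y$ therefore descend to holomorphic differentials on $U$ which are independent of all choices. Properties (i)--(iii) are inherited from $Y$.

For (iv), let $Y_0$ be a component of the preimage of the closure of $U_0$, which we may take to be smooth. Near a general point of $Y_0$, the map $f$ has the form $(x,y)\mapsto(x^N,y)$. So $\xi$ lifts to a holomorphic vector field tangent to $Y_0$. Thus $s_m(\V)(\xi)$ is bounded, and its boundary value is computed from the restriction of $f^*\V$ to $Y_0$.

The monodromy around $U_0$ has finite order and commutes with the monodromy of $\V_0$. The restriction of $f^*\V$ to $Y_0$ differs from the pull-back of $\V_0$ only by powers of this operator. So the two become isomorphic on a finite cover, and they have the same differentials $s_m$.
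\end{proof}

\end{document}
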